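\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Approximation by horseshoes for generic geodesic flows}
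\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D25, 37C20, 37B40, 53D25}
\keywords{Geodesic flows, entropy, horseshoes, zero Lyapunov exponents}

\begin{abstract}
Hyperbolic measures of positive entropy are approximated by horseshoes. For geodesic flows on manifolds of dimension at least three, positive entropy does not force hyperbolicity, and there may be no horseshoe at all. We prove that for a $C^r$ generic Riemannian metric on any closed manifold, $2\le r\le\infty$, every ergodic measure of positive entropy is approximated by horseshoes, both in entropy and in the weak* topology. In particular, generic geodesic flows satisfy Katok's intermediate entropy conjecture. We isolate a property of the metric, which we call being \emph{steerable}, under which zero Lyapunov exponents can be removed one after another, and we show that a random conformal perturbation has this property.
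\end{abstract}

\maketitle

\section{Introduction}

Ever since the work of Smale, the horseshoe has been the model for the way in which a smooth system produces entropy. In 1980 Katok \cite{K} showed that in low dimension it accounts for all of the entropy. An ergodic measure of positive entropy without zero Lyapunov exponents is approximated by horseshoes and, by Ruelle's inequality, the condition on the exponents is automatic for surface diffeomorphisms and for geodesic flows on surfaces. Two basic facts about these systems follow. Their periodic orbits grow at least at the rate of the topological entropy $h_{top}$, and every number in $[0,h_{top})$ is the entropy of an ergodic measure. Katok conjectured that the second fact holds in any dimension. See \cite{LT} for an account of this conjecture for diffeomorphisms and \cite{LSWW} for flows.

On a manifold of dimension at least three, a measure of positive entropy for the geodesic flow can have zero exponents transverse to the flow. There are metrics of positive entropy with no horseshoe, see Example~\ref{eg:prod}. The natural problem is then whether the conclusion of Katok's theorem holds for a generic metric. We show that it does. We say that an ergodic measure $\mu$ is \emph{approximated by horseshoes} if for every weak* neighbourhood $W$ of $\mu$ and every $\eps>0$ there is a horseshoe of topological entropy greater than $h(\mu)-\eps$, all of whose invariant probability measures lie in $W$.

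\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension at least two and let $2\le r\le\infty$. There is a residual set of $C^r$ Riemannian metrics on $M$ for which every ergodic measure of positive entropy of the geodesic flow is approximated by horseshoes. The same holds among the $C^r$ metrics conformal to any given smooth metric.
\end{theorem}

\begin{corollary}\label{cor:main}
For a metric in this residual set with $h_{top}>0$:
\begin{enumerate}
\item $h_{top}$ is the supremum of the entropies of the horseshoes;
\item every number in $[0,h_{top})$ is the entropy of an ergodic measure;
\item the number $P(T)$ of hyperbolic closed geodesics of length at most $T$ satisfies $\liminf_{T\to\infty}\frac1T\log P(T)\ge h_{top}$;
\item every ergodic measure of positive entropy is a weak* limit of measures carried by hyperbolic closed geodesics.
\end{enumerate}
\end{corollary}

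The difficulty is that an error made in a direction of zero exponent cannot be shadowed. A perturbation designed to correct the error will be met again by the orbit, creating new errors. Our strategy is to perturb first, at random and at all small scales, without reference to any measure, and only afterwards to choose orbits. In Section~\ref{sec:steer} we show that the perturbed metric is \emph{steerable}: whenever exponentially many orbit segments have nearly the same ends, there are other segments which realise any small displacement of the final point and of one Jacobi field. This rests on a lemma about product measures, proved in Section~\ref{sec:pat}. In Section~\ref{sec:zero} we use these detours to keep an orbit close to a typical one while a neutral Jacobi field is made to grow. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:gen}.

In higher dimension, earlier results of this kind assume some hyperbolicity. Katok's theorem applies to metrics of negative curvature and, in view of Knieper \cite{Kn}, to the measure of maximal entropy in rank one. For diffeomorphisms, D\'iaz, Gelfert and Santiago \cite{DGS} and Yang and Zhang \cite{YZ} approximated non-hyperbolic measures by horseshoes in partially hyperbolic settings with one-dimensional centre. The closest result for general metrics is that of Contreras \cite{C}, who proved that a $C^2$ open and dense set of smooth metrics has a horseshoe. His theorem does not compare the entropy of that horseshoe with $h_{top}$. The closing lemma of Rifford \cite{R} requires the $C^1$ topology on metrics, which is too weak to control derivatives of the flow. We stress that we assume no dominated splitting and no bound on the number of zero exponents, and that $r=\infty$ is allowed.

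Our proof uses several known ideas. The concatenation of returning orbit segments is due to Katok \cite{K}. Adjusting a central coordinate by a choice of itinerary is the principle behind the blenders of Bonatti and D\'iaz \cite{BD}. The counting in Section~\ref{sec:pat} is in the spirit of Kesten's pattern theorem \cite{Ke} and of the encoding arguments in \cite{ALWZ}.

Throughout, $\dim M=m+1$. We identify the unit tangent bundle of every metric with the bundle $SM$ of tangent rays, and write $\Phi_t$ for the geodesic flow. Thus $\Phi_t(-v)=-\Phi_{-t}v$. Lyapunov exponents are those of $D\Phi_t$ on the invariant contact distribution $N$, which has rank $2m$. They are counted with multiplicity and are symmetric about zero. We write $h(\mu)$ for the entropy of $\mu$ under $\Phi_1$.

\section{Entropy and horseshoes}\label{sec:pre}

This section collects the facts about entropy that we need. We fix a smooth Riemannian distance $d$ on $SM$ invariant under $v\mapsto -v$.

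\subsection{Horseshoes}
A \emph{horseshoe} is a compact, locally maximal hyperbolic set on which the flow is a suspension of an infinite transitive sub-shift of finite type. The following is the flow version of Katok's theorem. See \cite{K,KM,G} for the construction, and \cite{LY,LSWW,LMN} for flows.

\begin{theorem}[Katok]\label{thm:katok}
Consider a $C^2$ vector field without zeros on a closed manifold. Every ergodic measure of positive entropy whose only zero Lyapunov exponent is that of the flow direction is approximated by horseshoes.
\end{theorem}

\begin{remark}\label{rem:open}
A horseshoe persists under $C^1$ perturbations of the vector field, up to a homeomorphism and a time change both close to the identity \cite{FH}. So for $W$ open and $s>0$, the property of having a horseshoe of entropy greater than $s$ with all its invariant measures in $W$ is $C^2$ open in the metric.
\end{remark}

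\subsection{Entropy at a fixed scale}
We will need a substitute for upper semi-continuity of entropy that is valid in finite smoothness.

\begin{lemma}\label{lem:hk}
There are bounded functions $h_k(\Phi,\mu)$, defined for flows $\Phi$ on $SM$ and their invariant probability measures, such that $0\le h_k(\Phi,\mu)\le h(\mu)$ and $h_k(\Phi,\mu)\to h(\mu)$. Each $h_k$ is upper semi-continuous with respect to uniform convergence of $\Phi_1$ and weak* convergence of $\mu$.
\end{lemma}

\begin{proof}
Take a finite $1/k$-dense subset of $SM$. Let $\mathcal P_{k,t}$ be the partition generated by the balls of radius $t$ around its points, and put
\[
h_k(\Phi,\mu)=k\int_{1/k}^{2/k}h_\mu(\Phi_1,\mathcal P_{k,t})\,dt .
\]
These partitions have diameter at most $4/k$, so $h_k\to h$ by \cite[Theorem 8.3]{W}. Given $\mu$, the boundary of $\mathcal P_{k,t}$ is $\mu$-null for all but countably many $t$. For such $t$ the integrand is an infimum of functions continuous at $(\Phi,\mu)$. Fatou's lemma completes the proof.
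\end{proof}

\subsection{Close returns}
Let $\mu$ be ergodic with entropy $h$, and let $\mathcal B_T(x,\eps_0)$ be the set of points whose orbits stay within $\eps_0$ of that of $x$ during $[0,T]$. By the theorems of Brin and Katok \cite{BK} and Egorov, for every $\eps>0$ there are $\eps_0>0$, $T_0$ and a set $G_0$ with $\mu(G_0)>1-\eps$ such that
\begin{equation}\label{eq:BK}
e^{-(h+\eps)T}\le\mu(\mathcal B_T(x,\eps_0/2))\le\mu(\mathcal B_T(x,4\eps_0))\le e^{-(h-\eps)T}
\end{equation}
for $x\in G_0$ and $T\ge T_0$. The next lemma is a variant of the return time theorem of Ornstein and Weiss \cite{OW} which also covers returns with reversed velocity.

\begin{lemma}\label{lem:ret}
Let $\mu$ be an ergodic measure of entropy $h>0$ for the geodesic flow of a $C^2$ metric, and let $0<\eta<1$. For $\mu$-almost every $x$ and all large integers $t$,
\[
d(\Phi_{s'}x,\pm\Phi_sx)\ge e^{-\eta t}\qquad\text{whenever } t\le s \text{ and } s+1\le s'\le 2t .
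\]
\end{lemma}

\begin{proof}
Take $\beta\ge1$ with $\Lip\Phi_u\le e^{\beta|u|}$ and put $l=\eta t/(2\beta)$. Choose $\eps$ so small that $4\eps t\le(h-\eps)l/2$. Divide the points of $G_0$ violating the inequality into $O(t^6)$ classes, according to the sign and to the values of $s,s'$ up to $t^{-2}$. Fix a class and representative values $s,s'$. Each $x$ in the class satisfies
\[
d(\Phi_{s'+u}x,\pm\Phi_{s\pm u}x)=O(t^{-2})\qquad(0\le u\le l).
\]
If the sign is negative, then $s-u\in[0,s']$. If it is positive, iterating the relation at most $t$ times brings $s'+u$ back into $[s,s']$, with total error $O(1/t)$. In either case, two orbits of the class which are $\eps_0$-close during $[0,s']$ are $2\eps_0$-close during $[0,s'+l]$.

By \eqref{eq:BK}, a maximal $(s',\eps_0)$-separated subset of the class has at most $e^{(h+\eps)s'}$ points. So the class has measure at most
\[
e^{(h+\eps)s'-(h-\eps)(s'+l)}\le e^{4\eps t-(h-\eps)l}\le e^{-(h-\eps)l/2}.
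\]
Apply the Borel--Cantelli lemma and let $\eps\to0$.
\end{proof}

\section{Random patterns}\label{sec:pat}

Here we prove that a random configuration is very unlikely to lack a property which could be produced, in many unrelated ways, by changing two of its coordinates.

Let $Q$ and $\mathcal V$ be finite sets. A \emph{configuration} $\omega$ assigns to each \emph{site} $q\in Q$ either a value in $\mathcal V$, in which case $q$ is \emph{active}, or the symbol $\emptyset$. The coordinates are independent, and each takes each value in $\mathcal V$ with probability $p$. A \emph{pattern} is a configuration on a subset $U\subset Q$, its \emph{domain}. It \emph{occurs} in $\omega$ if it equals $\omega|_U$. Fix a family of patterns, each with $|U|\le u_0$ and with at most $w_0$ active sites, where $w_0\ge1$.

\begin{lemma}\label{lem:pat}
Let $\mathcal E$ be the set of configurations $\omega$ such that:
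\begin{enumerate}
\item no pattern of the family occurs in $\omega$;
\item there are pairwise disjoint sets $Z_1,Z_1',\dots,Z_J,Z_J'$, each consisting of $z$ inactive sites, such that for every $j$ and every $(q,q')\in Z_j\times Z_j'$, some assignment of values to $q$ and $q'$ makes a pattern occur.
\end{enumerate}
If $zp\le1$, and $k\ge1$ is an integer with $2k^2u_0\le Jz$, then
\[
\Prob(\mathcal E)\le C_k\left(\frac{w_0^2}{Jz^2p^2}\right)^k,
\]
where $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $\omega\in\mathcal E$ and fix sets as in (2). For each pair $(q,q')$ fix suitable values, and discard one of the two sites if the other suffices. We obtain a \emph{repair} $R$: a set of one or two sites, with values, such that a pattern occurs in the modified configuration $\omega+R$, but none occurs in $\omega+R'$ for $R'\subsetneq R$. Fix such a pattern. Its domain $U(R)$ contains $R$.

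Choose $j$ and then $(q,q')$ uniformly at random. A given repair $R$ arises with probability at most $J^{-1}z^{-|R|}$, and a given site is used with probability at most $1/(Jz)$. Call $(R_1,\dots,R_k)$ \emph{compatible} if $R_l\cap U(R_{l'})=\emptyset$ for $l\ne l'$. Then $k$ independent repairs are compatible with probability at least $1-k^2u_0/(Jz)\ge1/2$. For a compatible tuple, $\omega^+=\omega+R_1+\dots+R_k$ satisfies $\Prob(\omega^+)\ge p^{\sum|R_l|}\Prob(\omega)$. Summing over $\omega\in\mathcal E$ and compatible tuples, we get
\begin{equation}\label{eq:count}
\tfrac12\Prob(\mathcal E)\le\sum\Prob(\omega)\prod_{l=1}^kJ^{-1}z^{-|R_l|}\le J^{-k}(zp)^{-2k}\sum\Prob(\omega^+).
\end{equation}
It remains to show that a given $\omega^+$ appears at most $C_kw_0^{2k}$ times in the last sum.

We recover $A=\bigcup R_l$ from $\omega^+$ one site at a time. Order the family of patterns, and suppose that a proper subset $A'\subset A$ is known. Choose $l$ with $R_l\not\subset A'$ and put $R'=R_l\cap A'$. By compatibility, there is a pattern occurring in $\omega^+$ whose domain meets $A'$ exactly in $R'$. Take the first such pattern. If its domain avoided $A\setminus A'$, it would occur in $\omega+R'$, contrary to the definition of a repair. So one of its active sites belongs to $A\setminus A'$.

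Thus a new site of $A$ is specified by the set $R'$ and by one of at most $w_0$ active sites. This gives at most $(2k+1)^2w_0$ possibilities at each of at most $2k$ stages. Finally, $A$ determines $\omega$, and it can be divided into $R_1,\dots,R_k$ in at most $k^{2k}$ ways.
\end{proof}

\section{Steerable metrics}\label{sec:steer}

We now define steerable metrics and prove that they exist near any smooth metric, in its conformal class. Fix a smooth metric $g$, an integer $r\ge5$ and a number $h_0>0$. Multiplying a metric by a constant only rescales time, so we assume that the injectivity radius of $g$ exceeds $10$. We give $SM$ the Sasaki metric of $g$.

For $\phi\in C^r(M)$ with $\|\phi\|_{C^r}\le\eps_*$, where $\eps_*$ is a small constant depending on $g$, put $g_\phi=(1+\phi)^{-2}g$. Its geodesic vector field is
\begin{equation}\label{eq:field}
X_\phi=(1+\phi)X-(\nabla\phi)^\perp .
\end{equation}
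Here $X$ is the geodesic vector field of $g$, and $(\nabla\phi)^\perp(v)$ is the vertical lift of the component of $\nabla\phi$ orthogonal to $v$. All these flows preserve the same distribution $N$. Constants denoted by $C$ or $c$, and those implicit in $O(\cdot)$, are independent of $\phi$ and of the scale $i$ below. Fix $\beta\ge1$ with $\Lip\Phi_t\le e^{\beta|t|}$ for all such $\phi$.

\subsection{Steps and tracks}
Let $d_0$ be the dimension of the space of polynomials of degree at most two on $\R^{m+1}$, and put
\[
K=r+10,\qquad \kappa_1=\min\left\{\frac{h_0}{10\beta},\frac14\right\},\qquad\kappa=\frac{\kappa_1}{100d_0}.
\]
To a large integer $i$, the \emph{scale}, we attach the numbers
\[
\rho=e^{-i},\qquad a=\rho^K,\qquad B=\rho^{-\kappa},\qquad\delta=a\rho^2 .
\]
They will be the width of a perturbation, the size of the displacement it produces, a bound on distortion, and a negligible error.

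A \emph{chart} is a pair $\chi=(v,L)$ with $v\in SM$ and $L:\R^{2m}\to N_v$ an isomorphism. It parametrises a local section by $z\mapsto\exp_v(Lz)$. It is \emph{bounded} at scale $i$ if $\|L^{\pm1}\|\le B$. We compare charts by embedding $SM$ in a Euclidean space. Fix a $\delta$-dense subset $\mathcal N_i$ of the bounded charts with $|\mathcal N_i|\le e^{C_1i}$, where $C_1$ does not depend on $i$, and put
\[
n=\lceil 4C_1/h_0\rceil\, i .
\]

A \emph{type} is a pair $(u,\lambda)$ with $1\le u<m$ and $\lambda\in(0,1)$ rational. It gives a splitting $\R^{2m}=\R^u\times\R^{2m-2u}\times\R^u$. A \emph{model} is a matrix
\[
\Lambda=\diag(A,I,A')\qquad\text{with}\qquad\|A^{-1}\|,\|A'\|\le e^{-\lambda}.
\]
Let $\e$ be the first basis vector of the middle factor. Taking both copies of each factor, we split $\R^{2m}\times\R^{2m}$ as $\E^u\times\E^c\times\E^s$. On this space we use the maximum of the three Euclidean norms.

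Let $(v,L)$ and $(v',L')$ be bounded charts with $d(\Phi_1v,v')<\rho^2$. Flowing for a time $1+O(\rho)$ from the first section to the second defines, in coordinates, a map $f$ on the ball $|z|\le\rho^2$. It satisfies $\|D^2f\|\le CB^3$. We let $(z,\zeta)$ stand for the point $z$ together with the tangent vector $\rho\e+\zeta$. The derivative of $f$ then acts by
\[
F(z,\zeta)=\bigl(f(z),\,Df(z)(\rho\e+\zeta)-\rho\e\bigr).
\]

\begin{definition}
Let $b\in\E^c$ with $|b|\le a$. A pair of charts as above is a \emph{step with drift $b$} if
\[
|F(0)-b|<a/B\qquad\text{and}\qquad\|Df(0)-\Lambda\|<\rho\ \text{ for some model }\Lambda .
\]
A \emph{track with drift $b$} from $\chi$ to $\chi'$ is a sequence of charts $\chi=\chi_0,\dots,\chi_n=\chi'$ forming $n$ steps, one with drift $b$ and the others with drift $0$.
\end{definition}

\begin{remark}\label{rem:step}
The following hold for large $i$.
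\begin{enumerate}
\item For any step, $\|DF-\Lambda\oplus\Lambda\|\le CB^3\rho\le\rho^{1/2}$ on the ball of radius $4a$.
\item Moving either chart by at most $\delta$ changes $F(0)$ and $Df(0)$ by $O(B^3\delta)=o(a/B)$.
\item If $v'=\Phi_1v$ and $L'^{-1}D\Phi_1L$ is a model $\Lambda$, then $F(0)=0$ and $Df(0)=\Lambda$. We call such a pair of bounded charts \emph{exact}. By (2), it remains a step with drift $0$ when its charts are replaced by bounded charts within $\delta$ of them.
\end{enumerate}
\end{remark}

\begin{definition}
A \emph{regular segment} is a sequence of charts $(\Phi_jv,L_j)$, $0\le j\le n$, in which consecutive pairs are exact and
\[
d(\Phi_{s'}v,\pm\Phi_sv)\ge\rho^{1/2}\qquad\text{whenever } 0\le s\text{ and } s+1\le s'\le n .
\]
It \emph{joins} $(\chi,\chi')\in\mathcal N_i^2$ if its first and last charts are within $\delta$ of $\chi$ and $\chi'$. The pair $(\chi,\chi')$ is \emph{rich} if it is joined by at least $e^{h_0n}$ regular segments, the orbits of any two of which are at distance at least $1/i$ at some time in $[0,n]$.
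\end{definition}

\begin{definition}
The metric $g_\phi$ is \emph{steerable} if for every type the following holds at all large scales. For every rich pair $(\chi,\chi')$ and every $b\in\E^c$ with $|b|\le a$, there is a track from $\chi$ to $\chi'$ whose drift is within $a/B$ of $b$.
\end{definition}

\subsection{The effect of two bumps}
Let $Q_i$ be a maximal $\rho$-separated subset of $M$. Its points are the \emph{sites} of scale $i$. Let $\mathcal V_i$ be a $B^{-7}$-dense subset of the unit ball of polynomials of degree at most two, with $|\mathcal V_i|\le B^{8d_0}$. Fix a smooth $\vartheta:\R^{m+1}\to[0,1]$ equal to $1$ for $|y|\le2$ and to $0$ for $|y|\ge3$. For $q\in Q_i$, identify $T_qM$ isometrically with $\R^{m+1}$ and define
\[
\psi_{q,P}(x)=aB^3\,\vartheta(y)P(y),\qquad y=\rho^{-1}\exp_q^{-1}x .
\]

\begin{lemma}\label{lem:kick}
Let $i$ be large and let $(v,L)$, $(\Phi_1v,L')$ be an exact pair for $g_\phi$, with model $\Lambda$. Let $\gamma(t)$ be the foot point of $\Phi_tv$. Then two of the intervals $[0.1,0.2]$, $[0.4,0.5]$, $[0.7,0.8]$, say $I$ and $I'$, have the following property. For any sites $q,q'$ within $\rho$ of $\gamma(I),\gamma(I')$ respectively, and any $b\in\E^c$ with $|b|\le a$, there are $P,P'\in\mathcal V_i$ such that, after adding $\psi_{q,P}+\psi_{q',P'}$ to $\phi$, the point $\Phi_1v$ has moved by at most $\rho^3$ and
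\[
|F(0)-b|\le a/(2B),\qquad\|Df(0)-\Lambda\|\le\rho^2 .
\]
\end{lemma}

\begin{proof}
Put $w=\rho L\e$, so $\rho/B\le|w|\le\rho B$. Let $Y(t)$ be the projection of $D\Phi_tw$ to $TM$. This is a normal Jacobi field. For $\xi\perp\dot\gamma(t)$, let $V_t\xi$ be the image under $D\Phi_{1-t}$ of the vertical lift of $\xi$.

A non-trivial Jacobi field of $g$ vanishes at most once in $[0,1]$. By compactness, and since $\eps_*$ is small, this has two consequences. First, $|Y|\ge c|w|$ on two of the three intervals, which we take as $I,I'$. Second, for $s\in I$ and $s'\in I'$ the map $(\xi,\xi')\mapsto V_s\xi+V_{s'}\xi'$ is an isomorphism onto $N_{\Phi_1v}$, with inverse bounded by $C$. Choose $s,s'$ with $\gamma(s),\gamma(s')$ within $\rho$ of $q,q'$. We can then write
\begin{equation}\label{eq:target}
(L'\oplus L')b=(V_s\xi+V_{s'}\xi',\ V_s\eta+V_{s'}\eta'),\qquad |\xi|,|\xi'|,|\eta|,|\eta'|\le CaB .
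\end{equation}

Let $P$ lie in the unit ball and write $\psi=\psi_{q,P}$. By \eqref{eq:field}, adding $\psi$ to $\phi$ adds $\psi X-(\nabla\psi)^\perp$ to the vector field. Along our orbit this vanishes unless $|t-s|\le C\rho$. Its value, and its derivative applied to $D\Phi_tw$, are
\[
-(\nabla\psi)^\perp+O(aB^3)\qquad\text{and}\qquad-(\Hess\psi\cdot Y)^\perp+O(aB^4).
\]
Apply variation of constants to the flow $D\Phi_t$ on the tangent bundle of $SM$. The term involving $D^2\Phi$ is $O(|w|aB^3)$. The perturbation of this lifted flow has $C^1$ size $O(aB^3\rho^{-3})$, so the quadratic remainder is $O(a^2B^6\rho^{-6})=O(a\rho)$. In the coordinate $y$, the relevant piece of $\gamma$ is $O(\rho)$-close in $C^1$ to a line $y_0+\tau\nu$ with $|y_0|\le1$ and $|\nu|=1$. It follows that $\psi$ changes $(\Phi_1v,D\Phi_1w)$ by $(V_s\xi_P,V_s\eta_P)+O(aB^4\rho)$, where
\[
\xi_P=-\frac{aB^3}{1+\phi(q)}\nabla R_P(0),\qquad
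\eta_P=-\frac{aB^3}{1+\phi(q)}\Hess R_P(0)\,\frac{Y(s)}\rho ,
\]
and $R_P(x)=\int(\vartheta P)(y_0+x+\tau\nu)\,d\tau$ for $x\perp\nu$. Up to errors of the same order, the effects of the two bumps add, and projecting to the section changes nothing.

If $P$ is constant in the direction $\nu$, then $R_P(x)=P(y_0+x)R_1(x)$, and $R_1(0)\ge2$. So the gradient and the Hessian of $R_P$ at $0$ can be prescribed freely, by a polynomial $P$ of comparable norm. Moreover $|Y(s)|/\rho\ge c/B$, and a unit vector can be sent to any vector by a symmetric matrix of comparable norm. Hence there is $P$ of norm $O(1/B)$ with $\xi_P=\xi$ and $\eta_P=\eta$. Replacing it by the nearest element of $\mathcal V_i$ changes these vectors by $O(aB^{-3})$. Choose $P'$ in the same way.

By \eqref{eq:target} we obtain $|F(0)-b|\le CB(aB^{-3}+aB^4\rho)\le a/(2B)$. The other two assertions hold because the vector field has changed by $O(aB^3\rho^{-2})$ in the $C^1$ norm.
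\end{proof}

\subsection{Random conformal perturbations}
Fix a large integer $i_*$. For $i\ge i_*$, make each site $q\in Q_i$ active with probability $\rho$ and, if it is active, give it a uniformly distributed value $\omega_q\in\mathcal V_i$. All choices are independent. Let $\phi$ be the sum of the functions $\psi_{q,\omega_q}$ over the active sites of all scales. At each scale the supports have bounded overlap, so for every outcome
\[
\|\phi\|_{C^r}\le C\sum_{i\ge i_*}aB^3\rho^{-r}\le Ce^{-9i_*}.
\]

\begin{proposition}\label{prop:random}
The metric $g_\phi$ is almost surely steerable.
\end{proposition}

\begin{proof}
There are countably many types, so we may fix one. Let $\mathcal T_i$ be an $a/B$-dense subset of the ball of radius $a$ in $\E^c$, with at most $(CB)^{4m}$ elements. Say that scale $i$ \emph{fails} if for some rich pair and some $b\in\mathcal T_i$ there is no track with drift $b$. Richness is a closed condition on $\phi$ and the existence of a track is an open one, so this event is measurable. We show that its probability is summable, which suffices by the Borel--Cantelli lemma.

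Condition on all scales other than $i$, and let $\Phi'$ be the flow they define. Write $\omega$ for the configuration at scale $i$. For every $\omega$ the flow is within $\rho^3$ of $\Phi'$ up to time $2$. For $v\in SM$ let $U(v)$ be the set of sites of scale $i$ within $4\rho$ of the foot points of $\Phi'_tv$, $0\le t\le1$. Then $|U(v)|\le C/\rho$. Whether a pair of charts, the first based at $v$, is a step with a given drift depends only on $\omega|_{U(v)}$.

Call $\omega$ \emph{sparse} if each $U(v)$ contains at most $n$ active sites. Every $U(v)$ lies in one of $C\rho^{-2m-1}$ fixed sets of at most $C/\rho$ sites. So $\omega$ fails to be sparse with probability at most $C\rho^{-2m-1}C^n/n!\le e^{-i}$.

Now fix $(\chi,\chi')\in\mathcal N_i^2$ and $b\in\mathcal T_i$. Whenever a configuration admits a track from $\chi$ to $\chi'$ with drift $b$, based at $v_0,\dots,v_n$, consider its restriction to $\bigcup_{j<n}U(v_j)$. Our patterns are those restrictions with at most $w_0=n^2+2$ active sites. Their domains have at most $u_0=Cn/\rho$ sites. If a pattern occurs in $\omega$, then $\omega$ admits such a track.

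Suppose that $\omega$ is sparse, that $(\chi,\chi')$ is rich for $\omega$, and that there is no such track. We claim that $\omega$ belongs to the set $\mathcal E$ of Lemma~\ref{lem:pat}, with $J=\lceil\rho^{-\kappa_1}\rceil$ and $z=\lfloor c/\rho\rfloor$ for a constant $0<c\le1$.

Call $v$ and $v'$ \emph{apart} if $d(\Phi_tv,\pm\Phi_{t'}v')\ge\rho^{1/2}$ for all $t,t'\in[0,1]$. Consider the base points, at times $0\le j<n$, of the segments which make the pair rich. We first show that $J$ of them are pairwise apart. Otherwise take a maximal such collection. Every base point is then within $C\rho^{1/2}$ of $\Phi_\tau(\pm v')$ for some $v'$ in the collection and some $|\tau|\le2$. Record $v'$, the sign, and $\tau$ up to $i^{-2}$, at each time which is a multiple of $\lfloor i/(4\beta)\rfloor$. Segments with the same record remain within $C(\rho^{1/4}+i^{-2})<1/i$ of each other. Therefore
\[
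e^{h_0n}\le(10Ji^2)^{6\beta n/i},
\]
which is false for large $i$ since $6\beta\kappa_1<h_0$. Choose $J$ pairwise apart base points and call them \emph{marked}.

Write $\gamma_v$ for the geodesic arc of length one with initial velocity $v$. Suppose $\gamma_v(t_1)$ and $\gamma_v(t_2)$ are both within $10\rho$ of $\gamma_{v'}$. The inverse of the exponential map is Lipschitz, so $\Phi_{t_1}v$ is within $C\rho/|t_1-t_2|$ of $\pm\Phi_{t'}v'$ for some $t'\in[0,1]$. Hence, if $v$ and $v'$ are apart, the set of such times has diameter at most $C\rho^{1/2}$.

Let $v$ be marked, and let $I,I'$ be the intervals which Lemma~\ref{lem:kick} gives for the corresponding step of its segment. Remove from them the times at which $\gamma_v$ is within $10\rho$ of another marked arc, or of another arc of the same segment. The two adjacent arcs remove nothing. The other arcs of the segment are apart from $v$ by regularity. So we remove a set of measure at most $C(J+n)\rho^{1/2}=o(1)$. Since $\omega$ is sparse, there are sets $Z$ and $Z'$ of $z$ inactive sites within $\rho$ of what remains of $\gamma_v(I)$ and $\gamma_v(I')$. The $2J$ sets so obtained are pairwise disjoint.

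Given $(q,q')\in Z\times Z'$, assign the values provided by Lemma~\ref{lem:kick}. This does not affect the other steps of the segment. Replace the end charts by $\chi$ and $\chi'$. By Remark~\ref{rem:step} we obtain a track with drift $b$, and it involves at most $n^2+2$ active sites. This proves the claim.

We apply Lemma~\ref{lem:pat} with $p=\rho/|\mathcal V_i|$, so that $\frac c2B^{-8d_0}\le zp\le1$. For fixed $k$ and large $i$ we have $2k^2u_0\le Jz$, and
\[
\Prob(\mathcal E)\le C_k\bigl(Cn^4B^{16d_0}\rho^{\kappa_1}\bigr)^k\le e^{-k\kappa_1i/2}.
\]
There are at most $e^{2C_1i}(CB)^{4m}$ triples $(\chi,\chi',b)$. Taking $k$ large, we conclude that scale $i$ fails with probability at most $2e^{-i}$ for all large $i$.
\end{proof}

\section{Zero exponents}\label{sec:zero}

The metric is fixed throughout this section, and no further perturbation is made. Our aim is the following result.

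\begin{proposition}\label{prop:exp}
Let $g_\phi$ be steerable and let $\mu$ be an ergodic measure with entropy $h>8h_0$ and with a zero Lyapunov exponent. For every weak* neighbourhood $W$ of $\mu$ and every $\eps>0$ there is an ergodic measure $\mu'\in W$ with $h(\mu')>h-3\eps$ which has more positive exponents than $\mu$.
\end{proposition}

Let $u$ be the number of positive exponents of $\mu$. Then $1\le u<m$, the first inequality by Ruelle's inequality. By the Oseledets--Pesin reduction theorem \cite{KM} there are a type $(u,\lambda)$ and measurable isomorphisms $\mathcal L(x):\R^{2m}\to N_x$ such that
\[
\mathcal L(\Phi_1x)^{-1}D\Phi_1\,\mathcal L(x)=\diag(A(x),H(x),A'(x)),
\]
where $\|A^{-1}\|,\|A'\|\le e^{-\lambda}$ and $\|H^{\pm1}\|\le2$. Along almost every orbit, in both time directions, the norms of $\mathcal L^{\pm1}$ grow subexponentially. So do the norms of the products of $H$ and of their inverses.

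Let $\Omega$ be the product of $SM$ with the unit sphere of $\R^{2m-2u}$, and let
\[
S(x,w)=\left(\Phi_1x,\frac{H(x)w}{|H(x)w|}\right).
\]
There is an $S$-invariant probability measure $\hat\mu$ projecting to $\mu$ \cite[Section 1.5]{Ar}. For $y=(x,w)$, compose $\mathcal L(x)$ with a measurably chosen orthogonal map of the middle factor taking $\e$ to $w$. We obtain $\mathcal L(y)$ and $H(y)$ with the same properties and, in addition, $H(y)\e=e^{\sigma(y)}\e$ for a bounded function $\sigma$. Write $H_j$ and $\sigma_j$, $j\in\Z$, for the cocycles they generate over $S$, and put
\[
\chi_j(y)=\bigl(\Phi_jx,\ \mathcal L(S^jy)\diag(I,H_j(y),I)\bigr).
\]
Consecutive charts in this sequence form an exact pair whenever they are bounded. Finally, set
\[
\tau=\min\{\kappa/2,\lambda/8\},\qquad\varsigma=\tau/(2K).
\]

\subsection{Discs}
A \emph{disc} is the graph of a Lipschitz map $G=(G^c,G^s)$ from a closed ball centred at $0$ in $\E^u$ to $\E^c\times\E^s$. Its \emph{radius} is that of the ball, its \emph{slope} is $\Lip G$ and its \emph{offset} is $G(0)$. It is \emph{admissible} at scale $i$ if its radius is at least $a\rho^\tau$, its slope is at most $\rho^{1/4}$ and $|G(0)|\le a$.

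\begin{lemma}\label{lem:block}
Let $i$ be large. Consider between $i$ and $i^2$ consecutive steps at scale $i$, one with drift $b$ and the others with drift $0$. Every admissible disc has a compact subset which stays in the ball of radius $4a$ under the successive maps $F$, and is mapped onto a disc of radius $a$, slope at most $\rho^{1/4+\tau}$, and offset within $a\rho^\tau$ of $(G^c(0)+b,0)$.
\end{lemma}

\begin{proof}
Consider one step, with drift $b'$, and a disc with radius $R\in[a\rho^\tau,a]$, slope $s\le\rho^{1/4}$ and offset at most $3a$. The disc lies in the ball of radius $4a$. There, by Remark~\ref{rem:step},
\[
F=\diag(\hat A,I,\hat A')+b'+E,\qquad\Lip E\le\rho^{1/2},\quad|E|\le2a/B,
\]
where $\hat A=A\oplus A$ and $\hat A'=A'\oplus A'$. Note that $a/B=o(R)$. So for $|x'|\le\min\{a,e^{\lambda/2}R\}$ the equation $x=\hat A^{-1}(x'-E^u(x,G(x)))$ has a unique solution with $|x|\le R$, by the contraction principle. The solution is $e^{-\lambda/2}$-Lipschitz in $x'$, and has norm at most $2a/B$ when $x'=0$.

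Thus the image contains a disc of radius $\min\{a,e^{\lambda/2}R\}$ and slope at most $e^{-\lambda/2}(s+\rho^{1/2})$, with offset within $3a/B$ of $(G^c(0)+b',\hat A'G^s(0))$. We iterate this, and the offset remains less than $3a$. After at least $i$ steps the radius is $a$ and the slope is at most $\rho^{1/4+\lambda/2}+C\rho^{1/2}$. The offset is then within $a\rho^{\lambda/2}+3i^2a/B$ of the stated value.
\end{proof}

\begin{remark}\label{rem:cone}
The same computation applies to the linear maps $Df$ along these orbits. A subspace of $\R^{2m}$ which is a graph of slope at most $\rho^{1/4}$ over the first factor is carried to one of slope at most $\rho^{1/4+\tau}$. The first components of its vectors grow by a factor at least $e^{\lambda/2}$ at each step.
\end{remark}

\subsection{Reference orbits}
Fix $\theta\in(0,1)$, small in terms of $W$ and $\eps$. Choose a large $i_1$ and put $i_{k+1}=\lfloor(1+\varsigma)i_k\rfloor$. We write $\rho_k,a_k,\delta_k,n_k$ for the quantities at scale $i_k$. Let $t_k=\ell i_k$, where the integer $\ell$ is so large that $n_k+2\le\theta(t_{k+1}-t_k)$ for all $k$. The $k$-th \emph{window} is
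\[
\Delta_k=[t_k+1,\,t_k+1+n_k].
\]
Our orbits will leave the orbits of $\mu$ only during windows.

\begin{lemma}\label{lem:ref}
For $\hat\mu$-almost every $y$ and all large $k$:
\begin{enumerate}
\item for $|j|\le4t_k$, the chart $\chi_j(y)$ is bounded at scale $i_k$ and $\|H_j(y)^{\pm1}\|\le\rho_k^{-\varsigma}$;
\item the charts $\chi_j(y)$, $j\in\Delta_k$, form a regular segment which joins a rich pair.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from subexponential growth. Regularity then follows from Lemma~\ref{lem:ret} with $\eta=1/(2\ell)$.

Take $G_0$ and $\eps_0$ as in \eqref{eq:BK}, with error in the exponent at most $h/2$. For almost every $x\in G_0$ the integer return times to $G_0$ have positive density. So the first half of $\Delta_k$ contains one for all large $k$. Let $E_k$ be the set of $y$ for which there is such a return and the segment is regular, but joins no rich pair.

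If a pair is not rich, each regular segment joining it stays within $1/i_k$ of one of fewer than $e^{h_0n_k}$ fixed segments. Consider the points which follow a given one of these and lie in $G_0$ at a given time $j$ in the first half of $\Delta_k$. Their images under $\Phi_j$ lie in a single ball $\mathcal B_{n_k/2}(x',4\eps_0)$ with $x'\in G_0$. Hence $E_k$ is contained in a set of measure at most
\[
|\mathcal N_{i_k}|^2\,e^{h_0n_k}\,n_k\,e^{-hn_k/4}\le n_ke^{-h_0n_k/2}.
\]
This is summable, and $\mu(G_0)$ can be taken arbitrarily close to one.
\end{proof}

From now on $G_0$ and $\eps_0$ are those of \eqref{eq:BK} for the given $\eps$. Choose $k_0$ and a set $\Omega_0\subset\Omega$ of positive measure, lying over $G_0$, with two properties. Lemma~\ref{lem:ref} holds on $\Omega_0$ for all $k\ge k_0$, and the empirical measures of the flow converge to $\mu$ uniformly on $\Omega_0$. We are free to increase $k_0$, and we take it so large that
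\begin{equation}\label{eq:eta}
\eta=C\sum_{k\ge k_0}i_k^2\rho_k
\end{equation}
is small in terms of $W$ and $\eps_0$. Here $C$ is a large constant. Write $\rho_*=\rho_{k_0}$ and $a_*=a_{k_0}$. Shrinking $\Omega_0$, we may assume that $\chi_0(y)$ is within $\delta_{k_0}$ of a single chart $\chi_*\in\mathcal N_{i_{k_0}}$ for all $y\in\Omega_0$.

Since $\sigma_j/j\to0$ almost everywhere, Atkinson's recurrence theorem \cite{At} shows that almost every point of $\Omega_0$ belongs to infinitely many of the sets
\[
\Omega(T)=\{y\in\Omega_0: S^Ty\in\Omega_0,\ |\sigma_T(y)|<a_*^2\}.
\]
So $\sum_T\hat\mu(\Omega(T))=\infty$. We fix a very large $T$ with $\hat\mu(\Omega(T))\ge T^{-2}$.

\subsection{Loops}
Let $y\in\Omega(T)$, and take a disc in the chart $\chi_*$ which is admissible at scale $i_{k_0}$. We construct $T$ steps, from $\chi_*$ back to $\chi_*$, which carry a part of it onto another admissible disc. We call them a \emph{loop along $y$}.

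Let $k_1>k_0$ be the largest index with $t_{k_1+1}\le T/2$, so that $T\le4t_{k_1}$, and let $T'=\lfloor T/2\rfloor$. Cut $[0,T']$ at the times $t_{k_0+1},\dots,t_{k_1}$. This gives the \emph{rising blocks}, to which we assign the scales $i_{k_0},\dots,i_{k_1}$. Cut $[T',T]$ at $T-t_{k_1},\dots,T-t_{k_0+1}$. This gives the \emph{falling blocks}, with scales $i_{k_1},\dots,i_{k_0}$. A block of scale $i$ has length between $i$ and $i^2$.

Use the charts $\chi_j(y)$ on the rising blocks and $\chi_{j-T}(S^Ty)$ on the falling blocks, but use $\chi_*$ at times $0$ and $T$. By Remark~\ref{rem:step} and Lemma~\ref{lem:ref}, each block then consists of steps with drift $0$.

Suppose an admissible disc with offset $G(0)$ enters the rising block of scale $i_k$. By Lemma~\ref{lem:ref} and steerability, we can replace the charts over $\Delta_k$ by a track whose drift is within $a/B$ of $-G^c(0)$. The two adjoining pairs are still steps with drift $0$. By Lemma~\ref{lem:block}, a disc leaves the block with radius $a$, slope at most $\rho^{1/4+\tau}$ and offset at most $2a\rho^\tau$. In a falling block we change nothing, and the norm of the offset increases by at most $a\rho^\tau$.

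Between blocks we multiply the tangent vector by a scalar. We must check that the result is admissible for the next block, whose parameters we mark with a prime.

\emph{Between rising blocks.} Here $\rho'=\rho/\Upsilon$ with $e\le\Upsilon\le\rho^{-\varsigma}$. We multiply the vector by $1/\Upsilon$, so $\zeta\mapsto\zeta/\Upsilon$. The radius is then at least $a/\Upsilon\ge a'$, and the slope is at most $\Upsilon\rho^{1/4+\tau}\le\rho'^{1/4}$. The offset is at most $2a\rho^\tau\le a\Upsilon^{-K}=a'$.

\emph{At time $T'$.} The two charts have the same base point, and the change of coordinates is $\hat H=\diag(I,H_T(y),I)$. We multiply the vector by $e^{-\sigma_T(y)}$. Since $\hat H\e=e^{\sigma_T(y)}\e$, the effect is
\[
(z,\zeta)\mapsto(\hat Hz,\,e^{-\sigma_T(y)}\hat H\zeta).
\]
The radius remains at least $a/2$. The slope and the offset grow by a factor at most $4\rho^{-\varsigma}$, so the disc is admissible.

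\emph{Between falling blocks.} Here $\rho'=\Upsilon\rho$ with $e\le\Upsilon\le\rho'^{-\varsigma}$, and we multiply the vector by $\Upsilon$. The radius is at least $a=a'\Upsilon^{-K}\ge a'\rho'^\tau$, and the slope is at most $\Upsilon\rho^{1/4+\tau}\le\rho'^{1/4}$. The offset is at most $2\Upsilon a\le a'/4$.

\emph{At time $T$.} The disc has radius $a_*$, slope at most $\rho_*^{1/4+\tau}$ and offset at most $a_*/3$. We multiply the vector by $\alpha=e^{\sigma_T(y)-a_*}$, so $\zeta\mapsto\alpha\zeta+(\alpha-1)\rho_*\e$. As $|\alpha-1|\le2a_*$, the disc is admissible at scale $i_{k_0}$.

This completes the loop. Observe that the product of all the scalars used is $e^{-a_*}$.

\subsection{Proof of Proposition~\ref{prop:exp}}
Start with the flat disc of radius $a_*$ through the origin. Given any sequence $y_1,y_2,\dots$ in $\Omega(T)$, perform the corresponding loops in turn. The points of the initial disc which survive $p$ loops form a decreasing sequence of non-empty compact sets. So there is an orbit, with a tangent vector, which survives them all. Let $\mathcal K$ be the closure of the union of all these forward orbits.

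A step at scale $i$ takes time $1+O(\rho)$. By \eqref{eq:eta}, the duration of a loop is therefore within $\eta$ of $T$. Moreover, if the orbit of $v$ begins a loop along $y=(x,w)$ at time $s$, then
\begin{equation}\label{eq:close}
d(\Phi_{s+t}v,\Phi_tx)\le\eta\qquad\text{for }t\in[0,T]\setminus\Delta,\quad\text{where }\Delta=\bigcup_{k=k_0}^{k_1}\Delta_k .
\end{equation}
The set $\Delta$ has length at most $\theta T$. As $\theta$ and $\eta$ are small and $T$ is large, the empirical measure of every loop lies in a closed convex neighbourhood of $\mu$ contained in $W$. Hence every invariant measure on $\mathcal K$ lies in $W$.

Next we estimate the entropy. Choose a maximal set $\mathcal A\subset\Omega(T)$ such that the orbits of any two of its points are at distance at least $\eps_0$ at some time in $[0,T]\setminus\Delta$. Consider the orbits which are $\eps_0$-close to a given one outside $\Delta$. Subdivide them according to their position, up to $\eps_0e^{-\beta n_k}$, at the start of each window. This yields at most $e^{(2m+2)\beta\theta T}$ classes, within each of which the orbits stay less than $4\eps_0$ apart during $[0,T]$. By \eqref{eq:BK},
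\[
|\mathcal A|\ge T^{-2}e^{(h-\eps-(2m+2)\beta\theta)T}\ge e^{(h-2\eps)T}.
\]
For each word in $\mathcal A^p$ choose one of our orbits beginning with these loops. Record the integers $\lfloor s_j/\eta\rfloor$, where $s_j$ is the time at which its $j$-th loop begins. There are at most $4^p$ records. By \eqref{eq:close}, two orbits with the same record and different words are at distance at least $\eps_0/2$ at some time before $p(T+1)$. So the topological entropy of $\mathcal K$ is at least
\[
\frac{(h-2\eps)T-\log4}{T+1}>h-3\eps .
\]
By the variational principle, $\mathcal K$ carries an ergodic measure $\mu'$ with $h(\mu')>h-3\eps$.

It remains to count the exponents. Since we rescaled by $e^{-a_*}$ in each loop, the true image of our tangent vector after $p$ loops is, in the chart $\chi_*$,
\[
e^{pa_*}(\rho_*\e+\zeta_p)\qquad\text{with}\qquad|\zeta_p|\le Ca_*\le\rho_*/2 .
\]
Also, the subspace $\R^u\times\{0\}\times\{0\}$ returns after each loop as a graph of slope at most $\rho_*^{1/4}$, and the first components of its vectors have grown by at least $e^{\lambda T/2}$. This follows from Remark~\ref{rem:cone}, the gain $\rho^\tau$ in slope absorbing $\hat H$ and the changes of scale.

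Project to $N$ along the flow and put $\lambda'=a_*/T$. We find a constant $C_T$ such that at each point of our orbits there are a unit vector $w\in N$ and a $u$-dimensional subspace $N'\subset N$ with
\[
C_T^{-1}e^{\lambda't/2}\le|D\Phi_tw|\le C_Te^{2\lambda't},\qquad|D\Phi_tw'|\ge C_T^{-1}e^{\lambda t/4}|w'|
\]
for all $t\ge0$ and $w'\in N'$. By compactness the same is true at every point of $\mathcal K$. Therefore $\mu'$ has at least $u$ exponents in $[\lambda/4,\infty)$ and at least one in $[\lambda'/2,2\lambda']$. Since $0<2\lambda'<\lambda/4$, it has at least $u+1$ positive exponents. \qed

\section{Generic metrics}\label{sec:gen}

We first record what has been proved for a single conformal class, and then pass to a residual set.

\begin{theorem}\label{thm:dense}
Let $g$ be a smooth metric, $r\ge5$ an integer and $s>0$. There are functions $\phi$ of arbitrarily small $C^r$ norm such that, for the metric $(1+\phi)^{-2}g$, every ergodic measure of entropy greater than $s$ is approximated by horseshoes.
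\end{theorem}

\begin{proof}
After rescaling $g$ and $s$, take $h_0=s/8$. Proposition~\ref{prop:random} provides a steerable metric with $\phi$ as small as we wish. Apply Proposition~\ref{prop:exp} repeatedly, with a small loss of entropy each time. After fewer than $m$ applications we reach a measure with $m$ positive exponents, and hence with no zero exponent. Now apply Theorem~\ref{thm:katok}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal G$ be either of the Baire spaces of metrics in the statement. By Lemma~\ref{lem:hk}, for each $k$ the compact set
\[
\{(\mu,t):\mu\text{ is invariant and }0\le t\le h_k(\Phi,\mu)\}
\]
depends upper semi-continuously on the metric. By Fort's theorem \cite{F}, the points of continuity of each of these maps form a residual set. Let $W$ range over a countable base for the space of probability measures on $SM$, and let $s$ range over the positive rationals. Let $\mathcal U_{W,s}\subset\mathcal G$ be the open set described in Remark~\ref{rem:open}. Our residual set consists of the common points of continuity which lie in the boundary of no $\mathcal U_{W,s}$.

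Let $g$ be such a metric and let $\mu\in W$ be ergodic with $h(\mu)>s$. It suffices to prove that $g$ lies in the closure of $\mathcal U_{W,s}$.

Choose $k$ and $s'>s$ with $h_k(\Phi,\mu)>s'$. By continuity there are open neighbourhoods $\mathcal O_j$ shrinking to $g$ such that each metric in $\mathcal O_j$ has an invariant measure within $1/j$ of $\mu$ with $h_k\ge s'$. Take a smooth metric in $\mathcal O_j$ and apply Theorem~\ref{thm:dense} to it, with sufficiently high order of differentiability and sufficiently small $\phi$. We obtain a metric $g_j$ for which all ergodic measures of entropy greater than $s$ are approximated by horseshoes, and $g_j\to g$ in $C^2$. If $r=\infty$, then $g_j$ need not belong to $\mathcal G$. However, on smoothing $\phi$ we see that it is a $C^2$ limit of metrics in $\mathcal O_j$. By Lemma~\ref{lem:hk}, it has an invariant measure $\mu_j$ within $1/j$ of $\mu$ with $h(\mu_j)\ge s'$.

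Any limit of the ergodic decompositions of the $\mu_j$ is a distribution on the invariant measures of $g$ with barycentre $\mu$. Since $\mu$ is ergodic, it is the point mass at $\mu$. So the proportion of ergodic components of $\mu_j$ lying in $W$ tends to one. The entropies are uniformly bounded, so for large $j$ one of the components in $W$ has entropy greater than $s$.

Thus $g_j$ has a horseshoe of entropy greater than $s$ with all its measures in $W$. By Remark~\ref{rem:open}, $\mathcal O_j$ meets $\mathcal U_{W,s}$ for all large $j$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first statement follows from Theorem~\ref{thm:main} and the variational principle. A horseshoe carries ergodic measures of every entropy smaller than its own \cite{LSWW}, which gives the second. Its periodic orbits are hyperbolic and grow at the rate of its entropy \cite{Bo}, which gives the last two.
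\end{proof}

Our construction does not decide whether the measures of maximal entropy are themselves hyperbolic. We expect the following.

\begin{conjecture}
For a $C^\infty$ generic metric with $h_{top}>0$, the geodesic flow has a unique measure of maximal entropy, and this measure has no zero Lyapunov exponent.
\end{conjecture}

\section{Examples}

The first example shows that Theorem~\ref{thm:main} cannot be extended to all metrics when $\dim M\ge3$. The second describes manifolds on which the hypothesis of Corollary~\ref{cor:main} is automatic.

\begin{example}[Positive entropy and no horseshoe]\label{eg:prod}
Let $M$ be the Riemannian product of a closed hyperbolic surface and a flat torus of positive dimension. The geodesic flow of the surface is a subsystem, so $h_{top}>0$. Every geodesic of $M$ lies in a totally geodesic immersed flat plane, and so carries a non-zero parallel normal Jacobi field. Hence no orbit is hyperbolic and there is no horseshoe. By Theorem~\ref{thm:main}, for a generic conformal multiple of this metric the whole topological entropy is approximated by horseshoes.
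\end{example}

\begin{example}[Entropy forced by topology]
Suppose that $\pi_1(M)$ has exponential growth, or that $M$ is simply connected and rationally hyperbolic. Then every smooth metric on $M$ has $h_{top}>0$, see \cite[Chapter 5]{P}. So all the conclusions of Corollary~\ref{cor:main} hold for a $C^\infty$ generic metric on $M$, and for a generic metric in each smooth conformal class, with no assumption on curvature.
\end{example}

\end{document}
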